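\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cB}{\mathcal{B}}
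\newcommand{\hahn}{(\!(s^{\RR})\!)}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\CT}{CT}

\title{Landau-Ginzburg potentials for all terminal Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to every Fano variety $X$ with terminal singularities, of any dimension $n$, a convergent Laurent series $W_X$ in $n$ variables with nonnegative integer coefficients. We prove that its period is the regularized quantum period of $X$:
$$
\widehat{G}_X(t)=\frac{1}{(2\pi i)^n}\int\frac{1}{1-tW_X}\,\frac{dx_1}{x_1}\cdots\frac{dx_n}{x_n}.
$$
No anticanonical divisor, toric degeneration or Lagrangian torus is assumed to exist.

The series counts formal discs ending on a valuation of the function field. These discs are unchanged by flips, and a divisorial contraction removes exactly those which meet the exceptional divisor. Hence, in every dimension, the potential of a birational contraction of $X$ is obtained from $W_X$ by deleting terms.
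\end{abstract}

\maketitle

\section{Introduction}

Mirror symmetry predicts that the regularized quantum period of an $n$-dimensional Fano variety is the period of a function of $n$ variables, its Landau-Ginzburg potential \cite{CCGGK,Prz}. He and Sheshmani conjectured that the steps of the minimal model program correspond to explicit degenerations of these potentials \cite{HS}. He, Sheshmani and Yau proved the resulting identity of periods for birational contractions of terminal Fano threefolds \cite{HSY}. Their theorem does not address the potentials themselves, and to our knowledge no potential has been constructed for an arbitrary Fano variety, even a smooth one. In this paper we construct one for every terminal Fano variety and determine its behavior under birational maps.

There are two obstacles. The known general constructions count holomorphic discs ending on a torus, and they obtain the torus from extra structure which an arbitrary Fano variety is not known to have. Moreover, a birational comparison needs the same torus on all the models involved. We take the torus from the function field. A \emph{frame} consists of local coordinates $y_1,\ldots,y_n$ at a point of a smooth birational model, called its centre, and of positive weights $\omega_1,\ldots,\omega_n$ which are linearly independent over $\QQ$. It defines a non-archimedean torus $\{|y_i|=e^{-\omega_i}\}$ in every birational model at once.

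We define a set $\cB(X)$ of discs in $X$ ending on this torus, the analogues of discs of Maslov index two. Each $\sigma\in\cB(X)$ has a winding vector $\beta(\sigma)\in\ZZ^n$ and an intersection number $D\cdot\sigma$ with every Weil $\CC$-divisor $D$. Put
$$
W_{X,D}=\sum_{\sigma\in\cB(X)}e^{-D\cdot\sigma}x^{\beta(\sigma)},\qquad W_X=W_{X,0}.
$$
The frame also determines a Newton-Okounkov body $\Delta_X\subset\RR^n$ of $-K_X$. Our main results are the following.

\begin{theorem}[also Theorem~\ref{thm:mirror}]\label{thm:intro-mirror}
Let $X$ be a terminal Fano variety of dimension $n$, with any frame, and let $D$ be a Weil $\CC$-divisor on $X$.
\begin{enumerate}
\item The coefficients of $W_X$ are nonnegative integers, and $W_{X,D}$ converges absolutely near some torus $\Gamma=\{|x_i|=\rho_i\}\subset(\CC^\times)^n$.
\item For small $t$ we have
$$
\widehat{G}_{X,D}(t)=\frac{1}{(2\pi i)^n}\int_\Gamma\frac{1}{1-tW_{X,D}}\,\frac{dx_1}{x_1}\cdots\frac{dx_n}{x_n}.
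$$
\item If the origin is an interior point of $\Delta_X$, then $W_{X,D}$ is a Laurent polynomial.
\item If the centre of the frame is a general point of $X$, then the exponents of $W_X$ generate $\ZZ^n$ as a monoid.
\end{enumerate}
\end{theorem}

\begin{theorem}[also Theorem~\ref{thm:mmp}]\label{thm:intro-mmp}
Let $g:X\dashrightarrow X'$ be a birational map of projective terminal varieties which extracts no divisor, and let $E$ be the sum of the prime divisors which it contracts. Use the same frame on both sides. Then
$$
\cB(X')=\{\sigma\in\cB(X): E\cdot\sigma=0\}.
$$
If $X$ and $X'$ are Fano, then, coefficient by coefficient,
$$
\lim_{r\to+\infty}W_{X,D+rE}=W_{X',g_*D},\qquad
\lim_{r\to+\infty}\widehat{G}_{X,D+rE}=\widehat{G}_{X',g_*D}.
$$
\end{theorem}

For $\QQ$-factorial threefolds, $E$ prime and $D=0$, the last identity is the main theorem of \cite{HSY}. More generally, finitely many mutually birational terminal Fano varieties have a common resolution $Y$, and all their potentials are sums over subsets of the single set $\cB(Y)$. We also show that the quantum period of a terminal Fano variety satisfies a linear differential equation (Proposition~\ref{prop:ode}).

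We do not prove that the frame can always be chosen so that $W_X$ is a polynomial, as the strongest form of the mirror conjecture would require. Nor do we compare the potentials of different frames, or recover the other solutions of the quantum differential equation.

Laurent polynomial mirrors have been found for many explicit families, see \cite{CCGGK,Prz}. The idea that the potential counts discs of Maslov index two is due to Cho and Oh \cite{CO} and Auroux \cite{Aur}, among others. The closest general results are these. Tonkonog proved the period identity for the disc potential of a monotone Lagrangian torus, when there is one \cite{Ton}. Mandel \cite{Man} and Johnston \cite{Joh} proved it in the mirror algebra of a suitable anticanonical divisor, and Johnston deduced a Laurent mirror when the mirror variety contains a dense torus. Non-archimedean curves and discs in affine log Calabi-Yau varieties were counted in \cite{KY,KWY}, and our normalization of discs resembles the boundary condition of \cite{KWY}.

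We use two further ideas from earlier work. The interpretation of descendant invariants as volumes of spaces of based maps comes from Givental \cite{Giv} and Braverman \cite{Bra}. The definition of the period on a resolution, and the use of positive discrepancies to discard contributions, come from \cite{HSY}. The preprint \cite{Xu} is needed only for Theorem~\ref{thm:intro-mirror}(4) with $X$ singular.

The new input is that the ground field supplies the symmetry which $X$ lacks. We work over a field of Hahn series in a variable $s$. Since the weights are independent, this field has $n$ derivations which act on the torus as its invariant vector fields do. They give $n$ vector fields along every disc, and the wedge product of these plays the role of an anticanonical divisor. The derivations integrate to substitutions $s^{\omega_i}\mapsto s^{\omega_i}h_i(z)$ which depend on the coordinate $z$ of the disc. With these substitutions, any discs whose winding vectors add up to zero glue uniquely to a rational curve. This gives a counting formula for free rational curves on an arbitrary smooth projective variety (Theorem~\ref{thm:count}), from which the period identity follows.

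\subsection{Organization of the paper}

Section~\ref{sec:prelim} expresses quantum periods as volumes and sets up the rings of Hahn series.

Section~\ref{sec:discs} defines discs and proves the index inequality and the gluing statement.

Section~\ref{sec:count} proves the counting formula and deduces bounds for the number of discs on a rationally connected variety.

Section~\ref{sec:mmp} introduces the potential, gives examples, derives the differential equation and proves the main theorems.

\section{Preliminaries}\label{sec:prelim}

\begin{convention}
Varieties are defined over $\CC$. A terminal variety is normal with $\QQ$-Cartier canonical divisor, and need not be $\QQ$-factorial. Curve classes are numerical classes, and Gromov-Witten invariants are summed over the homology classes in a numerical class. For a class $\alpha$ on a smooth projective variety $Y$ we put $d(\alpha)=-K_Y\cdot\alpha$.
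\end{convention}

\subsection{Volumes of spaces of based curves}

\begin{definition}[Volume]
Give positive integer weights to the coordinates of an affine space over a field. Let $Z$ be a closed subscheme of pure dimension $d$ with homogeneous ideal. Its \emph{volume} is
$$
\vol(Z)=\lim_{\tau\to1}\,(1-\tau)^d\sum_{w\geq0}\dim\mathcal{O}(Z)_w\,\tau^w.
$$
\end{definition}

The volume depends additively on the cycle of $Z$. It is multiplied by the degree on passing to a finite equivariant cover. For a coordinate subspace it is the inverse of the product of the weights. In $\mathbb{G}_m$-equivariant intersection theory, with parameter $\hbar$, the integral of $1$ over $[Z]$ is $\vol(Z)\hbar^{-d}$.

\begin{construction}[Based curves]\label{con:based}
Let $Y$ be a smooth projective variety and $L$ a line bundle on $Y$. Let $\ell_0,\ldots,\ell_N$ be nonzero sections of $L$ which define a morphism $Y\to\PP^N$, birational onto its image. Let $k\supset\CC$ be an algebraically closed field, and let $q\in Y(k)$ lie over the generic point of $Y$. A \emph{based curve} is a morphism $f:\PP^1_k\to Y_k$ with $f(\infty)=q$.

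The non-free rational curves of bounded degree lie in a proper closed subset of $Y$ defined over $\CC$ \cite[II.3.10--11]{Kol}. So the based curves of class $\alpha$ form a smooth scheme of pure dimension $d(\alpha)$.

Put $m=L\cdot\alpha$. Let $\Aff_m$ be the affine space of tuples $(\gamma_0,\ldots,\gamma_N)$ of monic polynomials of degree $m$ in $z$, where the coefficient of $z^{m-w}$ has weight $w$. A based curve $f$ gives the point $\gamma(f)\in\Aff_m$ whose entries cut out the divisors $f^*\dv(\ell_j)$, and this point determines $f$. Let $Z_\alpha\subset\Aff_m$ be the reduced closure of the set of these points, and put
$$
\vol(\alpha)=\vol(Z_\alpha).
$$
This number does not depend on $k$ and $q$, since $Z_\alpha$ is defined over $\CC(Y)$.
\end{construction}

\begin{lemma}[Growth of volumes]\label{lem:growth}
Suppose that the sections $\ell_j$ embed $Y$. Then there is a constant $C$ such that, for all $m\geq1$,
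$$
\sum_{L\cdot\alpha=m}d(\alpha)!\,\vol(\alpha)\leq C^m,
$$
where the sum runs over the classes of based curves.
\end{lemma}

\begin{proof}
Let $Y$ be cut out by equations of degree at most $e$. They define a closed subset of $\Aff_m$ in which the based curves form an open subset. So each $Z_\alpha$ is a union of irreducible components of this closed subset. By B\'ezout's inequality, $\sum_\alpha\deg Z_\alpha\leq e^{(N+1)m}$.

Pass to the initial ideal of $Z_\alpha$ for a monomial order which refines the total degree. This preserves both the volume and the degree, and the resulting cycle is a sum of coordinate subspaces. The $j$-th smallest weight on $\Aff_m$ is at least $j/(N+1)$. Hence $d!\vol(\alpha)\leq(N+1)^d\deg Z_\alpha$, where $d=d(\alpha)\leq(N+1)m$.
\end{proof}

\subsection{Quantum periods of terminal Fano varieties}\label{subsec:periods}

Let $X$ be a terminal Fano variety. Choose a log resolution $p:Y\to X$ which is a composite of blow-ups with centres over the singular locus. Let $E_i$ be the exceptional prime divisors, so that
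$$
K_Y=p^*K_X+\sum_ia_iE_i,\qquad a_i>0.
$$
There is an effective exceptional divisor $F$ such that $-F$ is $p$-ample. Fix a small rational $\delta>0$ for which
$$
H=-p^*K_X-\delta F\ \text{ is ample},\qquad P=H+K_Y=\sum_ib_iE_i\ \text{ has all }b_i>0.
$$
For $\alpha\neq0$ put $N_\alpha=\langle\tau_{d(\alpha)-2}\,\pt\rangle^Y_{0,1,\alpha}$ if $d(\alpha)\geq2$, and $N_\alpha=0$ otherwise.

\begin{definition}[Quantum periods]
For a Weil $\CC$-divisor $D$ on $X$, identified with its strict transform on $Y$, put
$$
\widehat{G}_{X,D}(t)=1+\sum_{\substack{\alpha\neq0,\ d(\alpha)\geq2\\ E_i\cdot\alpha=0\ \forall i}}d(\alpha)!\,N_\alpha\,e^{-D\cdot\alpha}\,t^{d(\alpha)}.
$$
We write $\widehat{G}_X=\widehat{G}_{X,0}$, and $G_X$ for the same series without the factorials.
\end{definition}

The classes in the sum have $H\cdot\alpha=d(\alpha)$, so each coefficient is a finite sum. For smooth $X$ this is the usual definition. For threefolds it is the series $\widehat{G}^{\mathrm{res}}_{X,D}$ of \cite{HSY}, because the logarithmic invariants used there agree with these absolute invariants \cite[\S4.3]{HSY}. Independence of the resolution will follow from Theorem~\ref{thm:mirror}.

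\begin{proposition}[Descendants as volumes]\label{prop:gw}
Use $L=-rp^*K_X$ in Construction~\ref{con:based}, with sections which embed $X$. Let $\alpha\neq0$ satisfy $P\cdot\alpha\leq0$. Then $N_\alpha=\vol(\alpha)$, and both numbers vanish unless $E_i\cdot\alpha=0$ for all $i$.
\end{proposition}

\begin{proof}
We work over $k$. Let $\mathcal{G}$ be the stack of genus zero stable maps to $Y\times\PP^1$ of class $(\alpha,1)$ which have no bubble over $\infty$ and pass through $(q,\infty)$. Its virtual dimension is $d(\alpha)$. A point of $\mathcal{G}$ consists of a based curve $f'$, of some class $\alpha'$, and trees $T_l$ attached at points $z_l\in\Aff^1$.

Givental's morphism \cite{Giv} sends this point to
$$
\gamma(f')\cdot\prod_l(z-z_l)^{L\cdot T_l}\in\Aff_m.
$$
No curve of $L$-degree zero passes through $q$. So $\mathcal{G}$ is the full preimage of $\Aff_m$ in the space of all stable maps of class $(\alpha,1)$, and $\mathcal{G}\to\Aff_m$ is proper. It is equivariant for the scaling of $z$.

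The fixed locus of $\mathcal{G}$ is $\mathrm{ev}^{-1}(q)\subset\overline{M}_{0,1}(Y,\alpha)$, and its virtual normal bundle has Euler class $\hbar(\hbar-\psi)$. By virtual localization \cite{GP}, the equivariant integral of $1$ over $[\mathcal{G}]^{\mathrm{vir}}$ is $N_\alpha\hbar^{-d(\alpha)}$. It therefore suffices to show that $[\mathcal{G}]^{\mathrm{vir}}$ pushes forward to $[Z_\alpha]$.

Choose a proper closed subset $B\subset Y$, defined over $\CC$, which contains the $E_i$ and all non-free rational curves of $H$-degree at most $H\cdot\alpha$. For each $f'$ the set $f'^{-1}(B)$ is finite. Hence the points of $\mathcal{G}$ with given $\alpha'$ and with $j$ trees attached outside $B$ have an image of dimension at most
$$
d(\alpha')+j=H\cdot\alpha'-P\cdot\alpha'+j\leq H\cdot\alpha'+j.
$$
Each of these $j$ trees contains a free curve $C\not\subset B$, and $H\cdot C\geq-K_Y\cdot C\geq2$. Every other tree has positive $H$-degree. So if there is at least one tree, the dimension is less than $H\cdot\alpha$, and
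$$
H\cdot\alpha=d(\alpha)+P\cdot\alpha\leq d(\alpha).
$$
The locus without trees is unobstructed and maps injectively to $\Aff_m$. This proves that the pushforward is $[Z_\alpha]$.

Finally, a based curve has $E_i\cdot\alpha\geq0$ for all $i$, and $P\cdot\alpha\leq0$ then forces equality.
\end{proof}

\subsection{Hahn series}

For a $\CC$-algebra $R$ which is a domain, let $R\hahn$ be the ring of series $g=\sum_\rho g_\rho s^\rho$ with $g_\rho\in R$ and with well-ordered support in $\RR$ \cite{Neu}. It is complete for the multiplicative norm $|g|=e^{-\rho}$, where $\rho$ is the least exponent of $g$. For $|g|\leq1$ we write $\bar g=g_0$. Tuples and matrices carry the maximum norm. Put
$$
\KK=\CC\hahn,\qquad \OO=\CC[[z]]\hahn,\qquad \FF=\CC(\!(z)\!)\hahn.
$$
Then $\FF$ is a field and $\KK$ is algebraically closed. A superscript $\circ$ denotes the elements of norm at most one, and $\DD=\{z_0\in\KK:|z_0|<1\}$.

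Every $g\in\FF$ splits as $g^++g^-$, where $g^+\in\OO$ and $g^-$ involves only negative powers of $z$. We write $\res g\in\KK$ for the coefficient of $z^{-1}$. For $g\neq0$ we write $\ord g$ for the order in $z$ of the coefficient of the least power of $s$. Elements of $\OO$ can be evaluated at points of $\DD$. For $\tau\in\DD$, the translation $z\mapsto z-\tau$ is an isometric automorphism of $\FF$ which preserves $\OO$.

\begin{lemma}[Weierstrass preparation]\label{lem:weierstrass}
Every nonzero $g\in\OO$ is uniquely the product of a unit and a monic polynomial of degree $\ord g$ with roots in $\DD$. Hence $\OO$ is a principal ideal domain with set of closed points $\DD$, and the divisor of a nonzero $g\in\Frac\OO$ has degree $\ord g$.
\end{lemma}

\begin{proof}
Assume $|g|=1$ and put $e=\ord g$. The map $\OO\oplus\KK[z]_{<e}\to\OO$ given by $(a,b)\mapsto a\bar g+b$ is an isometric bijection. Since $|g-\bar g|<1$, so is $(a,b)\mapsto ag+b$. Write $z^e=ag+b$. Then $\bar b=0$ and $\bar a$ is a unit, so $a$ is a unit and $g=a^{-1}(z^e-b)$. Uniqueness follows from that of $(a,b)$.
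\end{proof}

Fix positive real numbers $\omega_1,\ldots,\omega_n$ which are linearly independent over $\QQ$. Choose an additive map $\chi:\RR\to\QQ^n$ which sends $\omega_i$ to the standard basis vector $\mathbf{e}_i$. The formula
$$
\partial_i\Bigl(\sum g_\rho s^\rho\Bigr)=\sum\chi_i(\rho)g_\rho s^\rho
$$
defines derivations of $\FF$ which preserve $\OO$ and $\KK$. They satisfy
\begin{equation}\label{eq:derivation}
|\partial_ig|\leq|g|\ \text{ for all }g,\qquad |\partial_ig|<1\ \text{ if }|g|\leq1.
\end{equation}

We also need their exponentials. If $a\in\FF^\circ$ and $\bar a\in\CC[[z]]$, put $\exp(a)=\exp(\bar a)\exp(a-\bar a)$. For $a\in(\OO^\circ)^n$ define
$$
\Theta_a\Bigl(\sum g_\rho s^\rho\Bigr)=\sum g_\rho\exp\bigl(\chi(\rho)\cdot a\bigr)s^\rho.
$$

\begin{lemma}[Substitutions]\label{lem:theta}
The map $\Theta_a$ is an isometric automorphism of $\FF$ over $\CC(\!(z)\!)$, and $\Theta_a(\OO)=\OO$. The set $(\OO^\circ)^n$ is a group under $a*b=a+\Theta_ab$, and $\Theta_a\Theta_b=\Theta_{a*b}$. Moreover,
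\begin{equation}\label{eq:lipschitz}
\Theta_a(s^{\omega_i})=s^{\omega_i}\exp(a_i),\qquad |\Theta_ag-\Theta_bg|\leq|a-b|\,|g|.
\end{equation}
\end{lemma}

\begin{proof}
The exponents in $\exp(\chi(\rho)\cdot a)$ lie in the monoid generated by the support of $a$, and this monoid is well ordered \cite{Neu}. Hence the defining sum has well-ordered support and only finitely many terms with each exponent, and it may be rearranged freely.

Since $\chi$ is additive, $\Theta_a$ is a ring homomorphism. It is isometric and maps $\OO$ into $\OO$. The composition law and \eqref{eq:lipschitz} are checked term by term, and the composition law makes $*$ associative with unit $0$.

By \eqref{eq:lipschitz}, the map
$$
b\longmapsto-\Theta_ba=-\bar a-\Theta_b(a-\bar a)
$$
is a contraction of $(\OO^\circ)^n$. Its fixed point is a left inverse of $a$. A monoid in which every element has a left inverse is a group, so each $\Theta_a$ is bijective on $\FF$ and on $\OO$.
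\end{proof}

\section{Lemmas on formal discs}\label{sec:discs}

In this section we fix the function field of an $n$-dimensional variety. A \emph{model} is a normal projective variety with this function field.

\subsection{Discs and their index}

\begin{definition}[Frames]
A \emph{frame} consists of a smooth model $V$, a closed point $o\in V$ called the centre, local coordinates $y_1,\ldots,y_n\in\mathcal{O}_{V,o}$, and weights $\omega_1,\ldots,\omega_n$ as above. Put
$$
\Omega=\frac{dy_1}{y_1}\wedge\cdots\wedge\frac{dy_n}{y_n}.
$$
For a nonzero $\phi\in\mathcal{O}_{V,o}\subset\CC[[y]]$, let $\nu(\phi)\in\ZZ^n$ be the exponent of the unique monomial of least weight in $\phi$. We extend $\nu$ multiplicatively to nonzero rational functions.
\end{definition}

Let $\eta\in\FF^n$ satisfy $|\eta_i|=e^{-\omega_i}$. Distinct monomials in $\eta$ have distinct norms. So substitution in Taylor series extends to an embedding $\phi\mapsto\phi(\eta)$ of the function field into $\FF$. We call $\eta$ a \emph{loop} and $\beta(\eta)=(\ord\eta_i)_i\in\ZZ^n$ its \emph{winding vector}. Then $\ord\phi(\eta)=\nu(\phi)\cdot\beta(\eta)$.

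\begin{definition}[Discs]
A \emph{disc} is a loop $\eta$ such that $\phi(\eta)\in\Frac\OO$ for every rational function $\phi$. It defines a morphism $f:\Spec\OO\to X$ to every model $X$. For a $\QQ$-Cartier divisor $D$ on $X$ put $D\cdot\eta=\deg f^*D$. If $X$ is terminal, the \emph{index} of $\eta$ on $X$ is
$$
\mu_X(\eta)=-\dv_X(\Omega)\cdot\eta.
$$
The disc is \emph{basic on $X$} if $\mu_X(\eta)=1$. It is \emph{trivial} if every $\eta_i$ is a unit of $\OO$.
\end{definition}

If $D$ is effective, then $D\cdot\eta\geq0$. For principal divisors, Lemma~\ref{lem:weierstrass} gives
\begin{equation}\label{eq:principal}
\dv(\phi)\cdot\eta=\nu(\phi)\cdot\beta(\eta).
\end{equation}
If the entries of a loop $\eta$ are units of $\OO$, then so is $\phi(\eta)$ for every $\phi\neq0$. Such a loop is therefore a trivial disc, and it meets no divisor.

The automorphisms $\Theta_a$ and the translations are isometric, fix $\CC$ and preserve $\OO$. Hence they send discs to discs and preserve all intersection numbers.

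The next lemma is a version with norms of the familiar argument that a rational curve through a general point is free.

\begin{lemma}[Positivity of the index]\label{lem:index}
Let $Y$ be a smooth model and $\eta$ a nontrivial disc. Then $\mu_Y(\eta)\geq1$. If equality holds, then $\beta(\eta)\neq0$.
\end{lemma}

\begin{proof}
Some $\eta_j$ has a zero or a pole in $\DD$. After a translation we may assume that it is at $z=0$.

Let $f:\Spec\OO\to Y$ be the morphism of $\eta$. The $\CC$-derivations $\partial_1,\ldots,\partial_n,\partial_z$ of $\OO$ define sections $\xi_1,\ldots,\xi_n,\xi_z$ of $f^*T_Y$. Consider the matrix $\Xi=(\partial_i\eta_j/\eta_j)$. Since $\eta_j$ is $s^{\omega_j}$ times an element of norm one, \eqref{eq:derivation} gives $|\Xi-1|<1$. So $\Omega(\xi_1,\ldots,\xi_n)=\det\Xi$ is nonzero and its divisor has degree zero. Therefore the divisor of the section $\xi_1\wedge\cdots\wedge\xi_n$ of $f^*\det T_Y$ has degree $\mu_Y(\eta)$. Let $g$ be the monic polynomial which defines this divisor.

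By Cramer's rule, $g\xi_z=\sum_ia_i\xi_i$ with $a_i\in\OO$. So the derivation $\delta=g\partial_z-\sum_ia_i\partial_i$ of $\OO$ kills every $\eta_j$. Let $z_0\in\DD$ be a zero or a pole of some $\eta_j$. The residue of $\delta\eta_j/\eta_j$ at $z_0$ is a nonzero multiple of the value of $\delta(z-z_0)$ at $z_0$. Hence
\begin{equation}\label{eq:zero}
g(z_0)+\sum_ia_i(z_0)\,\partial_iz_0=0.
\end{equation}
For $z_0=0$ this says that $g(0)=0$, so $\mu_Y(\eta)=\deg g\geq1$.

Suppose now that $\mu_Y(\eta)=1$ and $\beta(\eta)=0$. Then $g=z$, and
$$
\sum_ia_i\Xi_{ij}=z\,\partial_z\eta_j/\eta_j.
$$
The right side has norm at most one, and its reduction lies in $z\CC[[z]]$ because $\ord\eta_j=0$. The same holds for the $a_i$, since $|\Xi-1|<1$. Thus $|a_i(z_0)|<1$ for all $z_0\in\DD$. As $|\partial_iz_0|\leq|z_0|$, equation \eqref{eq:zero} forces $z_0=0$. So each $\eta_j$ is a unit times a power of $z$. This power is $\ord\eta_j=0$, which contradicts nontriviality.
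\end{proof}

\begin{corollary}[Basic discs on terminal models]\label{cor:terminal}
Let $X$ be a terminal model and $Y\to X$ any projective resolution. A disc is basic on $X$ if and only if it is basic on $Y$ and meets no exceptional divisor.
\end{corollary}

\begin{proof}
We have $\mu_X(\eta)=\mu_Y(\eta)+\sum_ia_i\,E_i\cdot\eta$, with all discrepancies $a_i>0$. A disc which is basic on $X$ is nontrivial, so Lemma~\ref{lem:index} applies.
\end{proof}

Any closed subset of $X$ of codimension at least two has an exceptional divisor as its preimage on some resolution. So a basic disc avoids all such subsets. In particular it lies in the smooth locus, and $D\cdot\eta$ is defined for every Weil divisor $D$.

\subsection{Normal forms}

Every loop with winding vector $\beta$ can be written componentwise as
$$
\eta=s^\omega z^\beta\exp(w),\qquad w\in(\FF^\circ)^n,\quad \bar w\in\CC[[z]]^n.
$$
We call $w$ a \emph{logarithm} of $\eta$. It is unique up to $2\pi i\ZZ^n$. If $\eta$ is a disc, Lemma~\ref{lem:weierstrass} shows that each entry of $z^\beta\exp(w^-)$ is a quotient of monic polynomials with roots in $\DD$. Then $-\res w_i$ is the sum of the zeros of $\eta_i$ minus the sum of its poles.

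\begin{definition}[Normalized discs]\label{def:normalized}
Let $\eta$ be a basic disc, and let $i$ be the least index with $\beta_i\neq0$. We say that $\eta$ is \emph{centred} if $\res w_i=0$. For a terminal model $X$, let $\cB(X)$ be the set of centred discs $\sigma$ which are basic on $X$ and have a logarithm $w_\sigma$ with $w_\sigma^+=0$.
\end{definition}

The automorphism $\Theta_a$ and the translation by $\tau\in\DD$ act on logarithms by
$$
a*w=a+\Theta_aw,\qquad T_\tau w=\beta\log(1-\tau/z)+w(z-\tau).
$$

\begin{lemma}[Normal form]\label{lem:normal}
The logarithms of basic discs on $X$ are exactly the elements
$$
w=a*T_\tau w_\sigma,\qquad a\in(\OO^\circ)^n,\quad\tau\in\DD,\quad\sigma\in\cB(X).
$$
The disc and its logarithm determine $(a,\tau,\sigma)$. The disc has the same winding vector and the same intersection numbers as $\sigma$.
\end{lemma}

\begin{proof}
Given $w$, the map $a\mapsto-(\Theta_aw)^+$ is a contraction with constant $|w-\bar w|<1$, by \eqref{eq:lipschitz}. So there is a unique $a$ with $(a*w)^+=0$. Thus the group $(\OO^\circ)^n$ acts freely on logarithms, and each orbit contains exactly one $w$ with $w^+=0$.

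Translations preserve the condition $w^+=0$, and under this condition $\res T_\tau w=\res w-\beta\tau$. So exactly one translate is centred.
\end{proof}

\subsection{Gluing}

Fix a smooth model $Y$ and $\lambda\in(\CC^\times)^n$. The substitution $y=s^\omega\lambda$ defines a point $q\in Y(\KK)$ over the generic point of $Y$, which we use as the base point.

The field $\KK(z)$ lies in $\CC(z)\hahn$. For $c\in\CC\cup\{\infty\}$, Laurent expansion at $c$ embeds the latter field in $\FF$. This identifies $\DD$ with the set of points of $\PP^1(\KK)$ which reduce to $c$.

\begin{definition}[Framed curves]
A based curve $f:\PP^1_\KK\to Y_\KK$ is \emph{framed} if all zeros and poles of the functions $\eta_i=y_i\circ f$ lie in $\KK^\circ$.
\end{definition}

\begin{lemma}[The discs of a framed curve]\label{lem:framed}
Let $f$ be a framed curve of class $\alpha$. For every $c$, the expansion of $\eta$ at $c$ is a disc $f_c$, whose morphism is the restriction of $f$. The disc $f_\infty$ is trivial, and
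$$
D\cdot\alpha=\sum_{c\in\CC}D\cdot f_c,\qquad d(\alpha)=\sum_{c\in\CC}\mu_Y(f_c),\qquad\sum_{c\in\CC}\beta(f_c)=0
$$
for every divisor $D$ on $Y$.
\end{lemma}

\begin{proof}
Each $\eta_i$ is $s^{\omega_i}\lambda_i$ times a quotient of monic polynomials of equal degree over $\KK^\circ$. So $|\eta_i|=e^{-\omega_i}$, and the expansion of $\eta$ at $\infty$ is a trivial disc.

The maps $\phi\mapsto\phi\circ f$ and $\phi\mapsto\phi(\eta)$ give two homomorphisms $\CC(Y)\to\KK[[z^{-1}]]$. They agree on $\CC(y_1,\ldots,y_n)$ and modulo $z^{-1}$. Since $\CC(Y)$ is finite and separable over $\CC(y_1,\ldots,y_n)$, they are equal. Thus $\phi(\eta)=\phi\circ f\in\KK(z)$ for all $\phi$, and the assertions follow.
\end{proof}

\begin{proposition}[Gluing]\label{prop:gluing}
Fix distinct points $c_1,\ldots,c_d\in\CC$. There is a bijection between
\begin{enumerate}
\item framed curves $f$ such that $f_{c_1},\ldots,f_{c_d}$ are basic and centred and all other $f_c$ are trivial;
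\item sequences $(\sigma_1,\ldots,\sigma_d)$ in $\cB(Y)$ with $\sum_k\beta(\sigma_k)=0$.
\end{enumerate}
It satisfies $D\cdot f_{c_k}=D\cdot\sigma_k$ for every $k$ and every divisor $D$.
\end{proposition}

\begin{proof}
Fix nonzero winding vectors $\beta_1,\ldots,\beta_d$ with sum zero. Let $i(k)$ be the least index with $\beta_{k,i(k)}\neq0$. Choose $\Lambda_k\in\CC[[z]]^n$ with
$$
\exp(\Lambda_k)=\lambda\prod_{l\neq k}(z+c_k-c_l)^{\beta_l}.
$$

We first claim that the curves in (1) with these winding vectors correspond to the collections of basic discs, with winding vectors $\beta_k$ and logarithms $w_k$, which satisfy
\begin{equation}\label{eq:gluing}
\res w_{k,i(k)}=0,\qquad w_k^+-\Lambda_k-\sum_{l\neq k}w_l^-(z+c_k-c_l)=0\qquad(1\leq k\leq d).
\end{equation}
Put $u_k=z^{\beta_k}\exp(w_k^-)$. A curve as in (1) has
\begin{equation}\label{eq:product}
\eta=s^\omega\lambda\prod_ku_k(z-c_k).
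\end{equation}
So $f_{c_k}$ has a unique logarithm which satisfies \eqref{eq:gluing}, and these logarithms determine $f$.

Conversely, given a solution of \eqref{eq:gluing}, define $\eta$ by \eqref{eq:product}. Its expansion at $c_k$ is the given disc. Its expansion at any other point, including $\infty$, is a trivial disc. Let $\phi\in\CC(Y)$, and let $Q\in\KK^\circ[z]$ be a monic polynomial which clears the poles of $\phi(\eta)$ in the $d$ given discs. Each coefficient of $Q\phi(\eta)\in\CC(z)\hahn$ is regular on $\CC$ and has a pole of order at most $\deg Q$ at $\infty$. Hence $Q\phi(\eta)\in\KK[z]$. So $\phi\mapsto\phi(\eta)$ takes values in $\KK(z)$ and defines a curve as in (1). This proves the claim.

By Lemma~\ref{lem:normal}, it remains to show that for given $\sigma_k\in\cB(Y)$ with winding vectors $\beta_k$, the system \eqref{eq:gluing} has exactly one solution of the form
$$
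w_k=a_k+\Theta_{a_k}\bigl(T_{\tau_k}w_{\sigma_k}\bigr).
$$
Since $|w_k-a_k|<1$, every solution has $|a_k-\Lambda_k|<1$. So it suffices to prove existence and uniqueness on the ball
$$
|a_k-\Lambda_k|\leq\theta,\qquad|\tau_k|\leq\theta\qquad(1\leq k\leq d)
$$
for every $\theta<1$ with $\theta\geq\max_k|w_{\sigma_k}|$.

On this ball, $T_{\tau_k}w_{\sigma_k}+\beta_k\tau_k/z$ has norm and Lipschitz constant at most $\theta$. With \eqref{eq:lipschitz} this gives
$$
w_k=a_k-\beta_kz^{-1}\Theta_{\Lambda_k}(\tau_k)+R_k,
$$
where $R_k$ has norm and Lipschitz constant at most $\theta$ as a function of $(a_k,\tau_k)$. Hence the left side of \eqref{eq:gluing} is a map $\Phi_0+\Phi_1$ from the ball of radius $\theta$ in $(\KK\times\OO^n)^d$ to itself. Here $\Phi_1$ is the contribution of the $R_k$ and has Lipschitz constant at most $\theta$, while $\Phi_0$ is additive in the variables $(\tau_k,a_k-\Lambda_k)$.

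The first components of $\Phi_0$ are
$$
-\beta_{k,i(k)}\,\Theta_{\Lambda_k}(\tau_k)\big|_{z=0},
$$
and $\tau\mapsto\Theta_{\Lambda_k}(\tau)|_{z=0}$ is an isometric automorphism of $\KK$. The second components are $a_k-\Lambda_k$ plus an additive function of the $\tau_l$ which does not increase norms. So $\Phi_0$ is an isometric bijection. The contraction $-\Phi_0^{-1}\Phi_1$ has a unique fixed point, which completes the proof.
\end{proof}

\section{Counting free rational curves}\label{sec:count}

Let $Y$ be a smooth projective variety with a frame. In this section we assume that the sections in Construction~\ref{con:based} satisfy
\begin{equation}\label{eq:sections}
\ell_i=y_i\ell_0\qquad(1\leq i\leq n).
\end{equation}
Since $L$ is big, this can be arranged by passing to a power of $L$ and adding sections.

\subsection{The counting formula}

We say that a sequence $(\sigma_1,\ldots,\sigma_d)$ in $\cB(Y)$ has \emph{total class} $\alpha$ if $\sum_kD\cdot\sigma_k=D\cdot\alpha$ for every divisor $D$ on $Y$. In that case $d=d(\alpha)$, and the winding vectors add up to zero by \eqref{eq:principal}. Conversely, by Proposition~\ref{prop:gluing}, every sequence whose winding vectors add up to zero has a total class.

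\begin{theorem}[The counting formula]\label{thm:count}
For every curve class $\alpha$ with $d=d(\alpha)\geq1$, the number of sequences in $\cB(Y)$ of total class $\alpha$ is finite and equal to $d!\,\vol(\alpha)$.
\end{theorem}

\begin{proof}
Form $Z=Z_\alpha$ over $\KK$, with the base point $y=s^\omega\lambda$. Let $\mathcal{Z}$ be its schematic closure in $\Aff_m$ over $\KK^\circ$, and let $\bar Z$ be the special fibre. The graded pieces of $\mathcal{O}(\mathcal{Z})$ are finitely generated and torsion free, hence free. So $\vol(\bar Z)=\vol(Z)$.

We use the following standard facts about a flat scheme of finite type over $\KK^\circ$ whose generic fibre has pure dimension $d$. It is of finite presentation \cite[I.3.4.7]{RG}. Its special fibre has pure dimension $d$, and every closed point of the special fibre is the reduction of a point of any given dense open subset of the generic fibre \cite[\S4]{OP}.

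We first find the components of $\bar Z$. By \eqref{eq:sections} and Lemma~\ref{lem:framed}, the point $\gamma(f)$ is defined over $\KK^\circ$ exactly when $f$ is framed. Define the \emph{type} of a disc $\eta$ to be the vector $(\dv(\ell_j)\cdot\eta)_{0\leq j\leq N}$. Every closed point of $\bar Z$ is then of the form
$$
\bar\gamma(f)=\Bigl(\prod_{c\in\CC}(z-c)^{\dv(\ell_j)\cdot f_c}\Bigr)_j
$$
for a framed curve $f$ of class $\alpha$. By Lemmas~\ref{lem:index} and~\ref{lem:framed}, at most $d$ of the discs $f_c$ are nontrivial, and if there are $d$ of them, they are all basic. So $\bar\gamma(f)$ has at most $d$ distinct roots, with finitely many possibilities for the exponents. Since $\bar Z$ has pure dimension $d$, each of its components is the image $Z_{\mathbf m}$ of a map
$$
\Aff^d\longrightarrow\Aff_m,\qquad(c_1,\ldots,c_d)\longmapsto\Bigl(\prod_k(z-c_k)^{m_{k,j}}\Bigr)_j,
$$
where $\mathbf m=(m_1,\ldots,m_d)$ is a sequence of types of basic discs.

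The winding vector $\beta_k=(m_{k,i}-m_{k,0})_{1\leq i\leq n}$ is nonzero, so $m_k\neq0$. Hence this map is finite. Its degree is the number $|\mathrm{Aut}\,\mathbf m|$ of permutations which fix $\mathbf m$. Thus $\vol(Z_{\mathbf m})=1/|\mathrm{Aut}\,\mathbf m|$, and
\begin{equation}\label{eq:multiplicities}
d!\,\vol(\alpha)=\sum_{\mathbf m}\operatorname{mult}_{Z_{\mathbf m}}(\bar Z).
\end{equation}
The sum runs over the finitely many ordered sequences of types of basic discs with $\sum_km_{k,j}=m$ for all $j$.

We now compute the multiplicity for a fixed $\mathbf m$. Let $\Aff'$ be the $\KK^\circ$-scheme of tuples of monic polynomials $p_{k,j}$ of degrees $m_{k,j}$ such that polynomials with different indices $k$ have invertible resultant. Multiplication $\gamma_j=\prod_kp_{k,j}$ is an \'etale morphism $\Aff'\to\Aff_m$. Let $\mathcal{Z}'$ be the preimage of $\mathcal{Z}$. With $i(k)$ as in the proof of Proposition~\ref{prop:gluing}, define $\pi:\mathcal{Z}'\to\Aff^d$ by
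$$
\pi_k=\frac{(\text{sum of the roots of }p_{k,i(k)})-(\text{sum of the roots of }p_{k,0})}{\beta_{k,i(k)}}.
$$
For distinct $c_1,\ldots,c_d\in\CC$, let $\zeta(c)$ be the point $p_{k,j}=(z-c_k)^{m_{k,j}}$ of the special fibre of $\Aff'$. The formula for $\pi$ takes the value $c$ at $\zeta(c)$.

Suppose that $Z_{\mathbf m}\subset\bar Z$, and choose $c\in\CC^d$ general. Near $\zeta(c)$, the reduced special fibre of $\mathcal{Z}'$ is the image of the section $\zeta$. By generic flatness, the special fibre is flat over $\Aff^d_\CC$ at this point, and its fibre there has length $\operatorname{mult}_{Z_{\mathbf m}}(\bar Z)$. By the fibrewise criterion, $\pi$ is flat at $\zeta(c)$. Since $\KK^\circ$ is henselian, the local ring of $\pi^{-1}(c)$ at $\zeta(c)$ is a free $\KK^\circ$-module of rank $\operatorname{mult}_{Z_{\mathbf m}}(\bar Z)$.

The generic fibre of $\mathcal{Z}'$ is reduced of pure dimension $d$. So over a dense open subset of $\Aff^d_\KK$, the morphism $\pi$ is \'etale and all points of its fibres come from based curves. A general $c\in\CC^d$ lies in this subset. Therefore the multiplicity is the number of framed curves of class $\alpha$ whose disc at $c_k$ is centred of type $m_k$ for each $k$. This also holds if $Z_{\mathbf m}\not\subset\bar Z$, as both numbers are then zero.

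For such a curve the discs at the $c_k$ are basic and all others are trivial, because the indices add up to $d$. By Proposition~\ref{prop:gluing}, the multiplicity is the number of sequences in $\cB(Y)$ of total class $\alpha$ with types $\mathbf m$. Now apply \eqref{eq:multiplicities}.
\end{proof}

\subsection{Rationally connected varieties}

The next two statements show that the discs can be counted one winding vector at a time.

\begin{lemma}[Existence of discs]\label{lem:span}
Let $g:\PP^1\to V$ be a very free rational curve through the centre $o$ of the frame. Then there is a sequence in $\cB(Y)$ whose winding vectors add up to zero and generate $\ZZ^n$ as a monoid. If $V=Y$, the sequence can be chosen with total class a multiple of $[g]$.
\end{lemma}

\begin{proof}
We may assume that $g(0)=o$. Choose $0<\varepsilon<\min_i\omega_i$ and an integer $e\geq2$ with $e\varepsilon>\max_i\omega_i$. Along $g(z^e)$, all summands of $T_V$ have degree at least $e$. So the map which sends a morphism $\PP^1\to V$ to its restriction modulo $z^e$ is smooth at $g(z^e)$. By Hensel's lemma there is a morphism $f_0$ over $\KK^\circ$ which reduces to $g(z^e)$ and satisfies
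$$
y_i\circ f_0\equiv s^{\omega_i}(s^{-\varepsilon}z-i)\pmod{z^e\KK^\circ[[z]]}\qquad(1\leq i\leq n).
$$

Let $f$ be the curve $f_0(s^\varepsilon/z)$, regarded as a curve on $Y$. On $\{|z|\geq1\}$, the function $y_i\circ f$ differs from $s^{\omega_i}(z^{-1}-i)$ by at most $e^{-e\varepsilon}<e^{-\omega_i}$. Hence $f$ is a framed curve for $\lambda=(-1,\ldots,-n)$, and its disc at $c=1/i$ has winding vector $\mathbf{e}_i$.

Let $\alpha$ be the class of $f$. In the notation of the preceding proof, $\bar\gamma(f)$ lies on some component $Z_{\mathbf m}$ of $\bar Z$. This component has positive multiplicity, so there is a sequence in $\cB(Y)$ of total class $\alpha$ with types $\mathbf m$. Since $\bar\gamma(f)\in Z_{\mathbf m}$, each $\mathbf{e}_i$ is the sum of some of the winding vectors of this sequence. Then $-\mathbf{e}_i$ is the sum of the others.
\end{proof}

\begin{proposition}[Finiteness]\label{prop:finite}
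Suppose that $Y$ is rationally connected and that the sections $\ell_j$ embed $Y$. There is a constant $C$ such that, for all $\beta\in\ZZ^n$ and $m\geq0$,
$$
\#\{\sigma\in\cB(Y):\beta(\sigma)=\beta,\ \dv(\ell_0)\cdot\sigma\leq m\}\leq C^{m+|\beta|}.
$$
\end{proposition}

\begin{proof}
There is a very free curve through every point of $V$ \cite[IV.3.9]{Kol}. By Lemma~\ref{lem:span}, the vector $-\beta$ is the sum of the winding vectors of $O(|\beta|)$ discs taken from a fixed finite set. Appending these discs to $\sigma$ gives a sequence whose total class has $L$-degree at most $m+O(|\beta|)$. Different discs $\sigma$ give different sequences. The bound follows from Theorem~\ref{thm:count} and Lemma~\ref{lem:growth}.
\end{proof}

\section{Potentials under the minimal model program}\label{sec:mmp}

\subsection{The potential}

Let $X$ be a terminal Fano variety with a frame.

\begin{definition}[The potential]
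For a Weil $\CC$-divisor $D$ on $X$, put
$$
W_{X,D}=\sum_{\sigma\in\cB(X)}e^{-D\cdot\sigma}x^{\beta(\sigma)}.
$$
If $\ell$ is a nonzero section of $-rK_X$, then $\ell\,\Omega^r$ is a rational function. Let $\Delta_X\subset\RR^n$ be the closed convex hull of the points $\nu(\ell\,\Omega^r)/r$, for all such $\ell$ and all $r>0$ with $rK_X$ Cartier. This is the Newton-Okounkov body of $-K_X$ (cf.\ \cite{LM}), with its origin fixed by $\Omega$.
\end{definition}

\begin{lemma}[Convergence]\label{lem:convergence}
Every $\sigma\in\cB(X)$ satisfies $v\cdot\beta(\sigma)\geq-1$ for all $v\in\Delta_X$. Only finitely many $\sigma\in\cB(X)$ have a given winding vector, and $W_{X,D}$ converges absolutely near some torus $\{|x_i|=\rho_i\}$.
\end{lemma}

\begin{proof}
Let $\sigma\in\cB(X)$ have winding vector $\beta$. For a nonzero section $\ell$ of $-rK_X$, equation \eqref{eq:principal} gives
\begin{equation}\label{eq:support}
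0\leq\dv(\ell)\cdot\sigma=r+\nu(\ell\,\Omega^r)\cdot\beta.
\end{equation}
This proves the first assertion. Every prime divisor on $X$ is contained in some $\dv(\ell)$, and $\beta\neq0$. So \eqref{eq:support} also gives $|D\cdot\sigma|=O(|\beta|)$ for each fixed $D$. By Corollary~\ref{cor:terminal}, the same holds for each fixed divisor on a resolution $Y$, and $\cB(X)\subset\cB(Y)$.

The variety $Y$ is rationally connected \cite{Zha}. By Proposition~\ref{prop:finite}, the number of $\sigma\in\cB(X)$ with winding vector $\beta$ is finite and at most exponential in $|\beta|$. Hence there is a constant $C$ such that
$$
\sum_{\beta(\sigma)=\beta}|e^{-D\cdot\sigma}|\leq C^{|\beta|}.
$$

Sections which satisfy \eqref{eq:sections} show that $\Delta_X$ contains a ball, say with centre $v$ and radius $\varepsilon>0$. Then $v\cdot\beta\geq\varepsilon|\beta|-1$ for every exponent $\beta$ of $W_X$. So the series converges absolutely near the torus $|x_i|=e^{-Rv_i}$ when $R$ is large.
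\end{proof}

\begin{example}[Toric varieties]
Let $X$ be toric and let $y$ be a basis of characters. Then $-\dv(\Omega)$ is the toric boundary. A basic disc meets the boundary exactly once, at an interior point of one toric divisor. So the elements of $\cB(X)$ are the loops $s^\omega z^b$, where $b$ runs over the primitive generators of the rays of the fan. We recover the usual mirror $W_X=\sum_bx^b$.
\end{example}

\begin{example}[A non-toric contraction]
Take affine coordinates $y_1,y_2$ on $\PP^2$, with the frame centred at the origin. Let $X$ be the blow-up of two distinct points $(0,-b_1)$ and $(0,-b_2)$ with $b_j\neq0$, and let $E_1,E_2$ be the exceptional curves. Then $-\dv(\Omega)$ is the strict transform of the three coordinate lines, and a basic disc meets it exactly once.

Suppose that the disc misses the line at infinity. Then $|y_2|<1$ on it, so it misses the $E_j$. This gives the two discs with monomials $x_1$ and $x_2$.

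Otherwise, up to translation, $y_2=s^{\omega_2}/z$. The zeros of $y_1$ lie on the $E_j$, and each $E_j$ is met at most once because $y_2+b_j$ has a single simple zero. We obtain one disc
$$
y_1=s^{\omega_1}z^{-1}\prod_{j\in J}\bigl(z+s^{\omega_2}/b_j\bigr)
$$
for each subset $J\subset\{1,2\}$. Hence
$$
W_{X,r_1E_1+r_2E_2}=x_1+x_2+\frac{(1+e^{-r_1}x_1)(1+e^{-r_2}x_1)}{x_1x_2}.
$$
For $r_1=r_2=0$ the period is $1+4t^2+6t^3+36t^4+\cdots$, that of the del Pezzo surface of degree seven. Sending $r_2$ and then $r_1$ to infinity gives the mirrors of the one-point blow-up of $\PP^2$ and of $\PP^2$.
\end{example}

\subsection{A differential equation}

For smooth $X$, the quantum period is annihilated by a differential operator coming from quantum cohomology. This remains true for singular $X$.

\begin{proposition}[The differential equation of the period]\label{prop:ode}
Let $p:Y\to X$ be as in \S\ref{subsec:periods}. Then $G_X(t)$ is annihilated by a nonzero linear differential operator with polynomial coefficients, of order at most $b=\sum_i\dim H^{2i}(Y,\QQ)$.
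\end{proposition}

\begin{proof}
Specialize the Novikov variables of $Y$ by $Q^\alpha=t^{H\cdot\alpha}\epsilon^{P\cdot\alpha}$. The exponents are rational with bounded denominators. Let $R$ be the ring of series $\sum c_{ij}t^i\epsilon^j$ with such exponents, where $i\geq0$, there are finitely many $j$ for each $i$, and $j-i$ is bounded below. It is a domain, stable under $\vartheta=t\partial_t$.

Quantum multiplication by $H$ only involves classes with $d(\alpha)\leq n+1$, and $j-i=-d(\alpha)$. So its matrix has entries in $R$. Put
$$
S(a)=\int_Ya\cup\pt+\sum_{\alpha\neq0}\sum_{k\geq0}Q^\alpha\langle a,\tau_k\,\pt\rangle_{0,2,\alpha}.
$$
The divisor equation and the topological recursion relation give $\vartheta S(a)=S(H*a)$, where $*$ now denotes the quantum product \cite{Giv}. Hence $\vartheta^kS(1)=S(v_k)$ for some $v_k\in H^{\mathrm{even}}(Y,\QQ)\otimes R$. A linear relation among $v_0,\ldots,v_b$ gives a nonzero operator of order at most $b$ over $R$ which annihilates $S(1)$.

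By the string equation and Proposition~\ref{prop:gw},
$$
S(1)=1+\sum_{\alpha\neq0}N_\alpha Q^\alpha=G_X(t)+(\text{terms with positive powers of }\epsilon).
$$
So the part of the operator of lowest order in $\epsilon$ annihilates $G_X$. It involves only finitely many powers of $t$, by the definition of $R$. Keeping the exponents of $t$ in one class modulo $\ZZ$ and multiplying by a power of $t$ gives the required operator.
\end{proof}

\subsection{The main theorems}

\begin{theorem}\label{thm:mirror}
Let $X$ be a terminal Fano variety of dimension $n$, with any frame, and let $D$ be a Weil $\CC$-divisor on $X$.
\begin{enumerate}
\item The coefficients of $W_X$ are nonnegative integers, and $W_{X,D}$ converges absolutely near some torus $\Gamma=\{|x_i|=\rho_i\}$.
\item Writing $\CT$ for the constant term, we have for small $t$
$$
\widehat{G}_{X,D}(t)=\sum_{d\geq0}\CT\bigl(W_{X,D}^d\bigr)t^d=\frac{1}{(2\pi i)^n}\int_\Gamma\frac{1}{1-tW_{X,D}}\,\frac{dx_1}{x_1}\cdots\frac{dx_n}{x_n}.
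$$
\item If the origin is an interior point of $\Delta_X$, then $W_{X,D}$ is a Laurent polynomial.
\item If the centre of the frame is a general point of $X$, then the exponents of $W_X$ generate $\ZZ^n$ as a monoid.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (1) and (3) follow from Lemma~\ref{lem:convergence}.

For (2), take $p:Y\to X$ as in \S\ref{subsec:periods}. Use $L=-rp^*K_X$, with sections which embed $X$ and satisfy \eqref{eq:sections}. For $d\geq1$, the constant term of $W_{X,D}^d$ is a sum over the sequences of length $d$ in $\cB(X)$ whose winding vectors add up to zero.

All discs meet the $E_i$ nonnegatively. So by Corollary~\ref{cor:terminal}, these sequences are exactly the sequences in $\cB(Y)$ whose total class $\alpha$ has $d(\alpha)=d$ and $E_i\cdot\alpha=0$ for all $i$. Each contributes $e^{-D\cdot\alpha}$. By Theorem~\ref{thm:count} and Proposition~\ref{prop:gw},
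$$
\CT\bigl(W_{X,D}^d\bigr)
=\sum_{\substack{d(\alpha)=d\\E_i\cdot\alpha=0\ \forall i}}d!\,\vol(\alpha)\,e^{-D\cdot\alpha}
=\sum_{\substack{d(\alpha)=d\\E_i\cdot\alpha=0\ \forall i}}d!\,N_\alpha\,e^{-D\cdot\alpha},
$$
and only finitely many sequences occur. This is the coefficient of $t^d$ in $\widehat{G}_{X,D}$. The integral formula follows by expanding in $t$, since $W_{X,D}$ converges absolutely on $\Gamma$.

For (4), we use that the smooth locus of a klt Fano variety is rationally connected \cite[Theorem~1.1 and Corollary~1.2]{Xu}. So it contains a very free rational curve through a general point. For smooth $X$ this is classical \cite[V.2.13]{Kol}. Apply Lemma~\ref{lem:span} to this curve, with $V=Y$. The total class of the resulting sequence has degree zero on every $E_i$, so its discs belong to $\cB(X)$.
\end{proof}

\begin{remark}
In particular, the coefficients $c_d$ of $\widehat{G}_X$ count closed walks on a lattice. They are nonnegative integers and satisfy $c_{d+e}\geq c_dc_e$.
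\end{remark}

\begin{theorem}\label{thm:mmp}
Let $g:X\dashrightarrow X'$ be a birational map of projective terminal varieties which extracts no divisor, and let $E$ be the sum of the prime divisors which it contracts. Identify the two function fields by $g$ and fix a frame. Then
$$
\cB(X')=\{\sigma\in\cB(X):E\cdot\sigma=0\}.
$$
In particular, flips and flops do not change this set. If $X$ and $X'$ are Fano, then for every Weil $\CC$-divisor $D$ on $X$ we have, coefficient by coefficient,
$$
\lim_{r\to+\infty}W_{X,D+rE}=W_{X',g_*D},\qquad
\lim_{r\to+\infty}\widehat{G}_{X,D+rE}=\widehat{G}_{X',g_*D}.
$$
\end{theorem}

\begin{proof}
Let $Y$ be a common resolution. The prime divisors on $Y$ which are exceptional over $X'$ are those exceptional over $X$ together with the strict transforms of the components of $E$. The normalization in Definition~\ref{def:normalized} does not involve the model. So the first assertion follows from Corollary~\ref{cor:terminal}, applied to $Y\to X$ and to $Y\to X'$.

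For $\sigma\in\cB(X')$ we have $D\cdot\sigma=g_*D\cdot\sigma$, because the two strict transforms on $Y$ differ by divisors exceptional over $X'$. Every other $\sigma\in\cB(X)$ has $E\cdot\sigma>0$, so its weight $e^{-(D+rE)\cdot\sigma}$ tends to zero. Each coefficient of $W_{X,D+rE}$ is a finite sum over discs. By the proof of Theorem~\ref{thm:mirror}, each coefficient of $\widehat{G}_{X,D+rE}$ is a finite sum over sequences of discs. Both limits follow.
\end{proof}

\end{document}
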